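\documentclass[11pt]{amsart}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\mc}{\mathcal}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{The Poisson law for practical numbers in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of practical numbers in $(x,x+\lambda\log x]$ obeys a Poisson law, and that the normalized gaps between consecutive practical numbers are exponentially distributed, both with respect to logarithmic density. We also show that almost all intervals of length $h\log x$ contain the expected number of practical numbers as soon as $h\to\infty$, which is best possible. The results are unconditional, and they hold equally for integers with dense divisors.
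\end{abstract}
\maketitle

\section{Introduction}

Write $n_{<p}$ for the largest divisor of $n$ whose prime factors are all less than $p$. Given an arithmetic function $\theta$, let $\B$ consist of the positive integers $n$ such that
\[
p\le\theta(n_{<p})\qquad\text{for every prime } p\mid n .
\]
We denote its members by $b_1<b_2<\cdots$ and its counting function by $B(x)$. Three choices of $\theta$ are of particular interest.

\begin{itemize}
\item The choice $\theta(n)=\sigma(n)+1$ gives the practical numbers, those $n$ for which every positive integer up to $n$ is a sum of distinct divisors of $n$ (see \cite{Mar,PW}).
\item The choice $\theta(n)=tn$, with $t\ge2$, gives the $t$-dense numbers, whose consecutive divisors have ratio at most $t$ (see \cite{Ten}).
\item The choice $\theta(n)=n+1$ gives $1$ and the even $\varphi$-practical numbers (see \cite{PTW}).
\end{itemize}

After work of Tenenbaum \cite{Ten} and Saias \cite{Saias}, Weingartner \cite[Theorem 1.2]{PDD} proved that in each case there is a constant $c>0$ with
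\begin{equation}\label{asymp}
B(x)\sim\frac{cx}{\log x}\qquad(x\to\infty).
\end{equation}
The mean spacing is thus of the same order as for the primes, and Margenstern \cite{Mar} and Melfi \cite{Mel} carried many conjectures about primes over to practical numbers.

Cram\'er's model predicts that the number of primes in $(x,x+\lambda\log x]$ follows a Poisson law. Gallagher \cite{Gal} deduced this from a uniform prime $k$-tuples conjecture, and Freiberg, Kurlberg and Rosenzweig \cite{FKR} gave a similar conditional result for sums of two squares. For practical numbers, Pomerance and Weingartner \cite{PW} obtained upper bounds of the expected order for $k$-tuples, and the lower bound $x/(\log x)^{9.5367}$ for pairs. Weingartner \cite{Smooth} showed that $[x-x^{0.4872},x]$ contains practical numbers for all large $x$. These results do not determine the distribution of the gaps. The theorems of Matom\"aki and Radziwi{\l}{\l} \cite{MR1,MR2} on almost all short intervals do not apply either, since $\B$ is not a multiplicative set.

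We determine the exact range in which \eqref{asymp} persists in almost all short intervals (Theorem \ref{thm1}). We then prove the Poisson law for $\B$ (Theorem \ref{thm2}) and the exponential law for its gaps (Corollary \ref{cor}).

\section{Statement of results}

We assume throughout that, for $m,n\ge1$,
\begin{equation}\label{theta}
\max(2,n)\le\theta(n)\ll n\log\log3n,\qquad \theta(n)\le\theta(mn)\le m^2\theta(n).
\end{equation}
The three examples satisfy \eqref{theta}, and \eqref{theta} implies \eqref{asymp} by \cite[Theorem 1.2]{PDD}. All constants may depend on $\theta$.

\begin{theorem}\label{thm1}
Let $\theta$ satisfy \eqref{theta}. If $H\le X$ and $H/\log X\to\infty$, then
\[
\frac1X\int_X^{2X}\Bigl|B(x+H)-B(x)-\frac{cH}{\log X}\Bigr|\,dx=o\Bigl(\frac H{\log X}\Bigr).
\]
\end{theorem}

Our main result describes what happens when $H/\log X$ stays fixed.

\begin{theorem}\label{thm2}
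Let $\theta$ satisfy \eqref{theta}. For $\lambda>0$ and an integer $k\ge0$, let $E$ be the set of real $x\ge1$ such that $(x,x+\lambda\log x]$ contains exactly $k$ members of $\B$. Then
\[
\lim_{X\to\infty}\frac1{\log X}\int_{E\cap[1,X]}\frac{dx}x=e^{-c\lambda}\frac{(c\lambda)^k}{k!}.
\]
\end{theorem}

The case $k=0$ shows that the condition $H/\log X\to\infty$ in Theorem \ref{thm1} cannot be relaxed. For practical numbers $c=1.33607...$ (see \cite{PW}), so the interval $(x,x+\log x]$ contains none of them with logarithmic frequency $0.2628...$

\begin{corollary}\label{cor}
Let $\theta$ satisfy \eqref{theta}. For $\lambda>0$, the set of indices $n$ with $b_{n+1}-b_n>\lambda\log b_n$ has logarithmic density $e^{-c\lambda}$. In particular, every element of $[0,\infty]$ is a limit point of $(b_{n+1}-b_n)/\log b_n$.
\end{corollary}

We expect Theorem \ref{thm2} and Corollary \ref{cor} to hold for natural density as well, but we do not prove this.

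Both proofs rest on the sieve bound in Lemma \ref{sieve}, a version of \cite[Theorem 4]{PW} whose dependence on the shifts and on their number is explicit. Theorem \ref{thm1} is proved with the iteration of Matom\"aki and Radziwi{\l}{\l} \cite{MR1}, using mean values for sparse sequences as in \cite{Ter,MR2}. Multiplicativity is replaced by the fact that a typical member of $\B$ stays in $\B$ when some of its prime factors are moved slightly.

For Theorem \ref{thm2} we show that $\B$ looks the same to the right of a typical member $b$ as to the right of a typical real number. We multiply $b$ and its neighbors by integers $d$ of many sizes. A bias would confine many of the products $bd$ to a very thin set. Our choice of multipliers gives that set a short description, and Lemma \ref{sieve} with a union bound rules this out. The use of dilations together with logarithmic averaging and an entropy count comes from Tao \cite{Tao}. Multipliers with many prime factors were used by Pilatte \cite{Pil}, following Helfgott and Radziwi{\l}{\l} \cite{HR}.

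\section{Preliminaries}

As usual, $P^+(n)$ and $P^-(n)$ are the largest and least prime factors of $n$, and $v_p$ is the $p$-adic valuation. Prime factors are counted with multiplicity unless we say otherwise. For $z\ge1$, let $\B_z$ be the set defined by $z\theta$ in place of $\theta$. It follows directly from \eqref{theta} that
\begin{equation}\label{closure}
\begin{split}
n\in\B_z,\ P^+(m)\le z\theta(n)\quad&\Longrightarrow\quad mn\in\B_z,\\
mn\in\B_z\quad&\Longrightarrow\quad n\in\B_{zm^2}.
\end{split}
\end{equation}

\begin{lemma}\label{known}
Let $x\ge2$.
\begin{enumerate}
\item[(i)] For $z\ge1$ and $v\ge2$, the number of $n\le x$ in $\B_z$ with $P^+(n)\le v$ is
\[
\ll\frac{x\log2z}{\log x}\exp\Bigl(-\frac{\log x}{3\log v}\Bigr).
\]
\item[(ii)] For $v\ge1$ and $t\ge2v$, the number of $t$-dense $n$ with $1<n\le x$ and $P^-(n)>v$ is $\ll x\log t/(\log(xt)\log2v)$.
\end{enumerate}
\end{lemma}

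\begin{proof}
See \cite[Proposition 1 and Lemma 4]{PW}, which build on \cite{Saias}. The additional term $O(1)$ in the latter is absorbed whenever our count is non-zero.
\end{proof}

\begin{lemma}\label{dens}
For $z\ge1$ and $Z\ge2$, let $\mc S(z,Z)$ be the set of integers with a divisor in $\B_z\cap[Z,\infty)$. This set is periodic and has density $\ll\log2z/\log Z$.
\end{lemma}

\begin{proof}
Every $n\ge1$ is uniquely of the form $am$ with $a\in\B_z$ and $P^-(m)>z\theta(a)$, and
\[
\sum_{a\in\B_z}\frac1a\prod_{p\le z\theta(a)}\Bigl(1-\frac1p\Bigr)=1,
\]
by \cite[Lemma 3 and Theorem 2(i)]{Sieve}. By \eqref{theta} and induction on the prime factors, every divisor of $n$ in $\B_z$ divides $a$. Thus $n\notin\mc S(z,Z)$ exactly when $a<Z$, and the required density is the part of the series with $a\ge Z$. The bound follows from Lemma \ref{known}(i) and partial summation.
\end{proof}

\begin{lemma}\label{sieve}
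There is a constant $C$ with the following property. Let $r\ge2$, $X\ge X_0(r)$, $2\le z\le\exp((\log X)^{0.99})$ and $q\le z^r$. Let $h_1,\dots,h_r\ge0$ be distinct integers. The number of $n\le X$ in a given class modulo $q$ with $n+h_i\in\B_z$ for all $i$ is at most
\[
\frac Xq\Bigl(\frac{Cr^4\log z}{\log X}\Bigr)^r\sum_{i<j}\ \sum_{\substack{d\mid h_i-h_j\\(d,q)=1}}d^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $Z=X^{1/(100r)}$ and $\mc S=\mc S(z,Z)$. Apart from $n<Z$, every $n$ counted has $n+h_i\in\mc S$ for all $i$. Multiplying prime factors in non-decreasing order until the product reaches $Z$, we see that $\mc S$ is the disjoint union of the sets
\[
\mc S_a=\{m: a\mid m,\ P^-(m/a)\ge P^+(a)\},
\]
taken over $a\in\B_z$ with $a/P^+(a)<Z\le a$. All these $a$ are at most $Z^3$.

Fix $a_1,\dots,a_r$. The integers $n$ in our class with $a_i\mid n+h_i$ for all $i$, if any, are of the form $n_0+t\operatorname{lcm}(q,a_1,\dots,a_r)$. For each $p<Z^3$, the conditions $n+h_i\in\mc S_{a_i}$ exclude either all classes of $t$ modulo $p$ or at most $r$ of them. Fix $t$ modulo the primes up to $2r$. For the other primes, the sieve condition of dimension $r$ holds with a constant $K_0=e^{O(r)}$. The fundamental lemma \cite[Lemma 6.8]{FI} gives an upper bound sieve that loses a factor at most $1+e^{9r-s}K_0^{10}$, provided the sifting variable $s$ is at least $9r+1$. At level $X^{1/3}$ we have $s=100r/9$. After summing over the at most $Z^{3r}$ tuples $(a_i)$, our count is at most
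\[
e^{O(r)}\frac Xq\,\mathbb P(n+h_i\in\mc S\text{ for all }i)+O_r(X^{1/2}),
\]
where $n$ is now Haar distributed on the given class in $\widehat{\mathbb Z}$.

Let $\Delta=\prod_{i<j}(h_i-h_j)$, and let $e_i$ be the part of $n+h_i$ composed of primes dividing $\Delta q$. If $p\nmid\Delta q$, at most one of the numbers $\nu_i=v_p(n+h_i)$ is non-zero. Hence, for non-decreasing $f_i\ge0$,
\[
\E\prod_if_i(\nu_i)=\prod_if_i(0)+\sum_i\bigl(\E f_i(\nu_i)-f_i(0)\bigr)\prod_{j\ne i}f_j(0)\le\prod_i\E f_i(\nu_i).
\]
We condition on the $e_i$ and apply this to one prime at a time. Since $\mc S$ is a set of multiples, the conditional probability that all $n+h_i$ lie in $\mc S$ is at most the product of the individual conditional probabilities. If $e_i\le\sqrt Z$, the $i$-th factor is at most the density of $\mc S(ze_i^2,Z/e_i)$, by \eqref{closure}. It is therefore $\ll\log(ze_i)/\log Z$, a bound that is trivial for larger $e_i$.

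Take $\varepsilon=1/(C'r^2\log z)$ with $C'$ a large constant. H\"older's inequality gives
\[
\E\prod_i\log(ze_i)\le(r/\varepsilon)^r\max_i\E(ze_i)^\varepsilon.
\]
The variable $e_i$ is stochastically dominated by $q$ times the corresponding part of an unconditioned Haar element. Thus
\[
\E(ze_i)^\varepsilon\le(zq)^\varepsilon\exp\Bigl(O\Bigl(\varepsilon\sum_{p\mid\Delta q}p^{-1/2}\Bigr)\Bigr)\ll\max_{j<l}\prod_{p\mid h_j-h_l,\ p\nmid q}(1+p^{-1/2}),
\]
and the result follows.
\end{proof}

\begin{lemma}\label{pairs}
\leavevmode
\begin{enumerate}
\item[(i)] For $z$ as in Lemma \ref{sieve} and $H_0,H\ge0$, the number of pairs $n,n'\in\B_z$ with $n\le X$ and $H_0<n'-n\le H_0+H$ is
\[
\ll X(H+\sqrt{H_0})(\log z/\log X)^2.
\]
\item[(ii)] Fix $g\in\mathbb N$ and $\beta>0$. Let $X$ be large, let $H\ge\beta g\log X$, and let $W\subset[0,X]$ be a union of at most $\varepsilon X/H$ disjoint intervals of length $H$. The number of multiples of $g$ in $\B\cap W$ is
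\[
\ll_\beta\sqrt\varepsilon\,X\log(2g)/(g\log X).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), sum Lemma \ref{sieve} with $r=2$ and $q=1$ over the shift. In (ii), the quotients by $g$ lie in $\B_{2g^2}$. By (i) and Lemma \ref{known}(i), the sum of the squares of the counts in the intervals is $\ll_\beta XH(\log2g)^2/(g\log X)^2$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{margin}
Fix $w\ge16$ and a bounded function $\kappa$ with $0\le\kappa(a)\le\frac12\log a$ for $a>w$. The number of $n\le x$ in $\B$ with a prime factor $p$ such that $a=n_{<p}$ satisfies $a>w$ and $p>ae^{-\kappa(a)}$ is
\[
\ll\frac x{\log x}\Bigl(\frac{\log\log w}{\log w}+\sum_{a\in\B,\ a>w}\frac{\kappa(a)}{a\log a}+o(1)\Bigr).
\]
\end{lemma}

\begin{proof}
Take the largest such $p$ and write $n=apm$. Then $a\in\B$, $P^-(m)\ge p>\sqrt a$, and $m$ is $ap$-dense by the maximality of $p$. Lemma \ref{known}(ii) leaves $O(x/(ap\log x))$ choices of $m>1$. The sum of $1/p$ over $ae^{-\kappa(a)}<p\le\theta(a)$ is $\ll(\kappa(a)+\log\log a)/\log a$, and we sum over $a$ using \eqref{asymp}. If $m=1$, then $a\ll_\kappa\sqrt x$ and $p\ll_\kappa\sqrt x\log\log x$. There are $o(x/\log x)$ such pairs.
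\end{proof}

Let $\mc A_w$ be the set of $n\in\B$ such that $p\le n_{<p}$ for all prime factors $p>w$. For large $w$, Lemma \ref{margin}, with $\sqrt w$ in place of $w$ and $\kappa=0$, shows that $\mc A_w$ omits a proportion $O(\log\log w/\log w)$ of $\B$.

\begin{lemma}\label{local}
Let $2\le w\le v\le v'$. Among the $n\le x$ in $\mc A_w$ with $P^+(n)>v'$,
\begin{enumerate}
\item[(i)] the number whose prime factors in $(v,v']$ have a given product $m$ is $\ll x\log(mv)/(m\log x\log v')$;
\item[(ii)] the number whose $v$-smooth part exceeds $v^t$ is $\ll e^{-t/3}x/\log x$, for $t\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $v$-smooth part $a$ of $n$ satisfies $a\in\B$, $a>v$ and $am>v'$. Moreover, $n/(am)$ is $2am$-dense. Lemma \ref{known}(ii) gives $O(x\log(am)/(am\log x\log v'))$ choices for this quotient. By Lemma \ref{known}(i),
\[
\sum_{a\in\B,\ P^+(a)\le v,\ a>v^t}\frac{\log a}a\ll e^{-t/3}\log v.
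\]
Taking $t=1$ yields (i), and taking $v'=v$ yields (ii).
\end{proof}

\section{Proof of Theorem \ref{thm1}}

From now on we write $L=\log X$. We begin with rather long intervals.

\begin{lemma}\label{long}
Uniformly for $X\le x\le4X$ and $XL^{-40}\le Y\le X$, we have $B(x+Y)-B(x)\sim cY/L$.
\end{lemma}

\begin{proof}
Let $V=e^{\sqrt L}$. Apart from $O(Xe^{-\sqrt L/3})$ exceptions, the members of $\B$ up to $5X$ are the products $mp$ with $m\in\B$ and $\max(V,P^+(m))<p\le\theta(m)$. The prime number theorem gives
\[
B(x+Y)-B(x)=\int_x^{x+Y}\psi(t)\,dt+O\bigl(Xe^{-L^{1/5}}\bigr),
\]
where $\psi(t)$ is the sum of $1/(m\log(t/m))$ over $m\in\B$ with
\[
m\max(V,P^+(m))<t\le m\theta(m).
\]
These $m$ exceed $X^{1/3}$ when $t\ge X$.

As $t$ varies over $[X,5X]$, the terms present throughout change by $O(L^{-3/2})$ in total, by \eqref{asymp}. The terms with $m\theta(m)$ or $mV$ in $[X,5X]$ also contribute $O(L^{-3/2})$. In the remaining terms, $m=m'q$ with $q=P^+(m)>V$, $m'\in\B$, $m'>X^{1/7}$ and $m'q^2\in[X,5X]$. They contribute $\ll\sum_{q>V}1/(Lq\log q)\ll L^{-3/2}$. Hence $\psi(t)=\psi(X)+O(L^{-3/2})$, and \eqref{asymp} forces $\psi(X)\sim c/L$.
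\end{proof}

Fix a large $\ell_1$, put $\ell_{j+1}=\ell_j^{1.1}$, and let $J$ be least with $\ell_J\ge L^{3/4}$. Implied constants in this section are independent of $\ell_1$, and $X$ is large in terms of $\ell_1$. For $1\le j\le J$, the $j$-th \emph{range} is the union of the intervals $(e^i,e^{i+1}]$ over integers $\ell_j\le i<\ell_j^{1.05}$. We cut each of these intervals into $2^j$ \emph{bins} of equal logarithmic length. The $j$-th range has at most $\ell_j^3$ bins. The left endpoint of a bin $I$ is denoted by $P_I$.

Call $n\in\B\cap[X,4X]$ good if it has at most one prime factor in each bin, has at least one in each range, and satisfies $p\le n_{<p}/e$ for all its prime factors $p>e^{\ell_1}$. By Lemmas \ref{known}(i), \ref{margin} and \ref{local}(i), the number of members that are not good is
\begin{equation}\label{bad}
\ll\frac XL\Bigl(\frac{\log\ell_1}{\ell_1}+\sum_{i\ge\ell_1}i^{-2}+\sum_j\ell_j^{-1/20}\Bigr)\ll\ell_1^{-1/20}\frac XL.
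\end{equation}

Let $\mc G$ consist of all integers obtained from a good $n$ by replacing, in every range, its least prime factor there by an arbitrary prime of the same bin. Since $\sum2^{-j}\le1$, we have $\mc G\subset\B\cap[X/e,4eX]$. For each $j$ we have the exact factorization
\begin{equation}\label{factor}
F(t):=\sum_{n\in\mc G}n^{-1-it}=\sum_IQ_I(t)R_I(t),\qquad Q_I(t)=\sum_{p\in I}p^{-1-it},
\end{equation}
where $I$ runs over the bins of the $j$-th range. Here $R_I(t)$ is the sum of $m^{-1-it}$ over a set of integers $m\asymp X/P_I$ in $\B_{z_j}$, where $z_j=e^{2\ell_{j+1}}$.

\begin{lemma}\label{mean}
Put $h_0=e^{\ell_2}$, $T_0=L^{20}$ and $T_1=X/(h_0L)$. For $T\ge T_1$,
\[
\int_{T_0\le|t|\le T}|F(t)|^2dt\ll e^{-\ell_1/20}\frac T{T_1L^2}.
\]
\end{lemma}

\begin{proof}
We use the standard inequality
\[
\int_{-T}^T\Bigl|\sum a_nn^{-it}\Bigr|^2dt\ll T\sum_{|\log(n/n')|\le1/T}|a_na_{n'}|.
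\]
If $|a_n|\le1$ and $a_n$ is supported on $\B_z\cap[N,2N]$, where $X^{1/2}\le N\le X^2$ and $2\le z\le z_J$, then Lemmas \ref{known}(i) and \ref{pairs}(i) give
\begin{equation}\label{mv}
\int_{-T}^T\Bigl|\sum a_nn^{-1-it}\Bigr|^2dt\ll\frac{\log^2z}{L^2}\Bigl(1+\frac{TL}N\Bigr).
\end{equation}
This proves the lemma for $T>X$, so we assume $T\le X$.

Put $\alpha_j=\frac1{10}-\frac1{20j}$. Let $\mc U_j$ be the set of $t$ in the domain of integration for which $j$ is the least index such that $|Q_I(t)|\le P_I^{-\alpha_j}$ for all bins $I$ of the $j$-th range. Let $\mc U$ be the set of remaining $t$. Since $P_I\le h_0$ in the first range, \eqref{factor} and \eqref{mv} show that $\mc U_1$ contributes $\ll\ell_1^{O(1)}e^{-\ell_1/10}T/(T_1L^2)$.

If $j\ge2$ and $t\in\mc U_j$, then $|Q_{I'}(t)|>P_{I'}^{-\alpha_{j-1}}$ for some bin $I'$ of the preceding range. With $k=\lceil\log P_I/\log P_{I'}\rceil$, we obtain
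\[
\int_{\mc U_j}|F|^2\le\ell_j^9\max_{I,I'}P_I^{-2\alpha_j}P_{I'}^{2k\alpha_{j-1}}\int_{-T}^T|Q_{I'}^kR_I|^2.
\]
The coefficients of $Q_{I'}^kR_I$ are at most $(k+1)!$. By \eqref{closure} they are supported on $\B_{z_j}$, in $O(\ell_j^2)$ dyadic intervals with $X\ll N\le X^2$. Each of $(k+1)!$, $P_{I'}^k/P_I$ and $\ell_j^{O(1)}$ is at most $P_I^{O(\ell_{j-1}^{-1/20})}$. Since $2(\alpha_j-\alpha_{j-1})\ge1/(10j^2)$, the estimate \eqref{mv} bounds the last display by $O(e^{-\ell_j/(20j^2)}T/(T_1L^2))$. The sum over $j\ge2$ is acceptable.

For $\mc U$ we need three known estimates. If $t$ runs over $M$ points of $[-X,X]$ spaced at least $1$ apart, and $N\le X^2$, then
\[
\sum_t\Bigl|\sum_{n\le N}a_nn^{-it}\Bigr|^2\ll\bigl(N+\min(X,M\sqrt X)\bigr)L\sum|a_n|^2,
\]
by \cite[Theorems 9.4 and 9.6]{IK}. Also, the Vinogradov--Korobov zero-free region gives
\[
Q_I(t)\ll_A\frac L{1+|t|}+L^{-A}\qquad(|t|\le X)
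\]
for the bins of the last range, since $\log P_I\ge L^{3/4}$ there (see \cite[Lemma 2]{MR0}).

At each $t\in\mc U$, one of these bins has $|Q_I(t)|>P_I^{-1/10}$. We apply the discrete mean value estimate to $Q_I^k$ with $k=\lceil L/\log P_I\rceil$. As $k!=X^{o(1)}$, any $1$-spaced subset of $\mc U$ has $M\le X^{1/5+o(1)}$ points. Hence $\sum_t|R_I(t)|^2\ll L$ on such a subset. Since $Q_I(t)\ll L^{-10}$ for $T_0\le|t|\le X$, equation \eqref{factor} gives $\int_{\mc U}|F|^2\ll L^{-13}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For a set $\mc E$ of integers, let
\[
\Psi_\delta(\xi;\mc E)=\frac1\delta\sum_{n\in\mc E,\ \xi<\log n\le\xi+\delta}\frac1n.
\]
The Fourier transform of $\Psi_\delta(\,\cdot\,;\mc G)$ is $F(t)(e^{i\delta t}-1)/(i\delta t)$. Take $\delta_1=1/T_1$ and $\delta_2=T_0^{-2}$. The two multipliers differ by $O(1/T_0)$ for $|t|\le T_0$, and by $O(\min(1,T_1/|t|))$ everywhere. Plancherel's theorem and Lemma \ref{mean} give
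\[
\int|\Psi_{\delta_1}(\xi;\mc G)-\Psi_{\delta_2}(\xi;\mc G)|^2d\xi\ll e^{-\ell_1/20}L^{-2}.
\]
Together with \eqref{bad} and Lemma \ref{long}, this yields
\[
\int_X^{3X}\Bigl|\Psi_{\delta_1}(\log t;\B)-\frac cL\Bigr|\,dt\ll\ell_1^{-1/20}\frac XL.
\]

The integral of $\Psi_{\delta_1}(\log t;\B)$ over $(x,x+H]$ counts members of $\B$ in this interval with weight $1+O(\delta_1)$, and other members with weight $0$. The only exceptions lie within $4h_0L$ of an endpoint and have weight at most $1$. The mean value in the theorem is therefore $O(\ell_1^{-1/20}H/L+h_0)$. We let $X\to\infty$ and then $\ell_1\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}

Define
\[
\langle f\rangle=\frac1{\log L}\int_X^{XL}f(x)\frac{dx}x,\qquad
\mu(\mc E)=\frac L{\log L}\sum_{n\in\mc E,\ X<n\le XL}\frac1n.
\]
All parameters other than $X$ are fixed as $X\to\infty$, and we usually suppress terms $o(1)$ in relations involving $\mu$. Thus $\mu(\B)=c$. For $\mc E\subset\B_z$ and bounded $f$, we have
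\begin{equation}\label{dilate}
\int_{d\mc E}f(n/d)\,d\mu(n)=\frac1d\int_{\mc E}f\,d\mu.
\end{equation}

Fix $\lambda$ and $k$. Let $G_{\mc E}(x)$ be $1$ if $(x,x+\lambda L]$ contains exactly $k$ members of $\mc E$, and $0$ otherwise. Our main task is to prove
\begin{equation}\label{palm}
\int_\B G_\B\,d\mu=c\langle G_\B\rangle+o(1).
\end{equation}

Let $0<\delta<1$. We choose integers
\[
T,\quad K,\quad j_0,\quad u,\quad S,\quad C_0,\quad s,\quad y
\]
in this order, each sufficiently large in terms of $\lambda$, $\delta$ and its predecessors. Put
\[
U=\frac{\lambda L}T,\qquad\phi_{\mc E}(x)=G_{\mc E}(x)-\frac1{T^2}\sum_{0\le t<T^2}G_{\mc E}(x+tU).
\]

The following objects depend on $y$. Let $w=\exp((\log y)^{1/10})$ and $y'=\exp(\log^2y)$. Let $\mc Q_0$ be the set of primes in $(w,\exp\sqrt{\log y}\,]$, and let $\mc P$ be the set of primes in $(y,y^{1+1/j_0}]$. We have $\Lambda:=\sum_{p\in\mc P}1/p\asymp1/j_0$.

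Put $j_i=j_{i-1}^{1.1}$, and let $i_1$ be least with $j_{i_1}\ge(\log y)^{1/4}$. In this section the \emph{bins} are the intervals $I_j=(y^{1/(j+1)},y^{1/j}]$ with $j_0\le j<j_{i_1}$. They lie above $\mc Q_0$, and $\sum_{p\in I_j}1/p\asymp1/j$. For $1\le i\le i_1$, the $i$-th \emph{group} consists of the bins with $j_{i-1}\le j<j_i$.

Call $n$ \emph{admissible} if it has at most one prime factor in each bin and at least one in each group. In each group we \emph{mark} the occupied bin of least index. The \emph{orbit} of $n$ consists of the integers obtained by replacing the prime in each marked bin by any prime of that bin, and the prime factors in $\mc P$ by equally many primes of $\mc P$.

\begin{lemma}\label{orbits}
There are arbitrarily large $y_1<\dots<y_S$ such that $\B$, apart from a set of measure at most $3\delta$, splits into sets $\B^{(1)},\dots,\B^{(S)}$ with the following property. For $y=y_\nu$, the set $\B^{(\nu)}$ is a union of orbits. Its members have exactly $u$ prime factors in $\mc P$, and at most $C_0\log\log y$ distinct prime factors in $\mc Q_0$.
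\end{lemma}

\begin{proof}
Call $b\in\B$ regular for $y$ if it is admissible, has no prime factor in $\mc P$, and has its orbit contained in $\B$. We first show that the other members have measure at most $\delta$. We may restrict attention to $\mc A_w$. By Lemma \ref{local}(i), the first two conditions fail on a set of measure
\[
\ll\sum_{j\ge j_0}j^{-2}+\sum_{i\ge1}\frac{j_{i-1}}{j_i}+\frac1{j_0}\ll j_0^{-1/10}.
\]
Suppose they hold, and let $p>w$ divide $b$. Then $a=b_{<p}\ge p$. Moving the marked primes preserves the order of the prime factors. It changes $\log(p/a)$ by at most
\[
\kappa(a)=12\min\Bigl(\frac{\log y}{j_0^2},\frac{\log^2a}{\log y}\Bigr),
\]
because $I_j$ has logarithmic length at most $j^{-2}\log y$ and the marked bins lie in different groups. The orbit lies in $\B$ if $p\le ae^{-\kappa(a)}$ for all such $p$. By Lemma \ref{margin}, this fails on a set of measure $O(1/j_0)$.

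Let $\mc C_y$ be the set of admissible $n$ with exactly $u$ prime factors in $\mc P$, such that every member of the orbit has its $y'$-smooth part in $\B$. It is a union of orbits, and membership depends only on the $y'$-smooth part. Choose the $y_\nu$ so that the bins for $y_{\nu+1}$ lie above $y_\nu'$.

Let $\mc E=\B\setminus\bigcup_\nu\mc C_{y_\nu}$, and let $\mc E_\nu$ consist of its members that are regular for $y_\nu$. Suppose $m$ is a product of $u$ primes of $\mc P$, for $y=y_\nu$. By \eqref{closure}, the large members of $m\mc E_\nu$ lie in $\B\cap\mc C_{y_\nu}$. They lie in no earlier $\mc C_{y_{\nu'}}$, and they determine $m$. These sets are therefore disjoint as $\nu$ and $m$ vary. Since $\sum_m1/m\ge\Lambda^u/u!$, equation \eqref{dilate} gives $S(\mu(\mc E)-\delta)\le O_{u,j_0}(1)$. Hence $\mu(\mc E)\le2\delta$.

Assign each $b\in\B\setminus\mc E$ to the least $\nu$ with $b\in\mc C_{y_\nu}$. This index is constant on the orbit of $b$ for $y=y_\nu$. We discard $b$ if that orbit is not contained in $\B$. In that case $b$ has a prime factor $p>y'$ with $p>b_{<p}/y^{u+1}$, so Lemma \ref{margin} bounds the measure lost by $O(u/\log y)$. We also discard $b$ if it has too many distinct prime factors in $\mc Q_0$. Lemma \ref{local}(i), applied to intervals $(v,v^2]$, shows that their mean number on $\mc A_w$ is $O(\log\log y)$. This loses $O(1/C_0)$ for each $\nu$, and the total discarded is at most $\delta$.
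\end{proof}

Now fix $y$, a marked bin in each group, and a non-empty set $\mc Q\subset\mc Q_0$. Put $R_i=\lceil j_{i-1}^{1/2}\rceil$ and $R=\lfloor(\log y)^{1/3}\rfloor$. Note that
\begin{equation}\label{Ri}
R_1\cdots R_i\ge(j_i/j_0)^5,\qquad\prod_{i\le i_1}(R_i+1)\le\log^3y.
\end{equation}
Let $\mc M$ be the set of integers composed of $R_i$ distinct primes from the $i$-th marked bin, for every $i$, and $R$ primes from $\mc Q$, not necessarily distinct. Even after multiplication by one more prime from each marked bin, these integers are at most $y$. Put $\Sigma=\sum_{d\in\mc M}1/d$, so that $1/y\le\Sigma\le2\log y$.

Let $\mc R$ be the set of members of $\mc A_y$ that have at least $s$ prime factors in $\mc Q$ and whose $y$-smooth part is at most $y'$. The dilates $d\mc R$, for $d\in\mc M$, overlap heavily.

\begin{lemma}\label{overlap}
For $X^{1/2}\le Y\le X^2$, the product set $\mc M\mc R$ has $O(\Sigma(\log y)^{1-s/4}Y/L)$ members up to $Y$.
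\end{lemma}

\begin{proof}
Let $H_l$ be the sum of $1/m$ over products $m$ of $l$ primes of $\mc Q$. Summing over the same $m$, we have
\[
(l+1)H_{l+1}=\sum_m\sum_{q\in\mc Q}\frac{v_q(m)+1}{mq}\le H_l\Bigl(\log\log y+\frac lw\Bigr).
\]
Hence $H_{R+s}\le H_R(\log y)^{-s/4}$. In a member of $\mc M\mc R$, move $s$ primes of $\mc Q$ from the second factor to the first. The second factor then lies in $\B_y$, by \eqref{closure}. The possible first factors have reciprocal sum $\Sigma H_{R+s}/H_R$, so Lemma \ref{known}(i) gives the result.
\end{proof}

A \emph{cell of level $l$} is an interval $(iK^lU,(i+1)K^lU]$ with $i\in\mathbb Z$. For $d\in\mc M$, define $l=l(d)\ge0$ by $K^{l+1}\le d<K^{l+2}$. Let $A_d(x)$ be the mean of $\phi_{\mc R}(\xi/d)$ over the points $\xi\in U\mathbb Z$ in the cell of level $l$ that follows the one containing $x$. Then $|A_d|\le1$, and $A_d(bd)$ is a mean of values of $\phi_{\mc R}$ on $(b,b+2U/K]$.

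\begin{lemma}\label{core}
Let $\mc T\subset\B$ be a union of orbits with the given marked bins. Assume that its members have exactly $u$ prime factors in $\mc P$ and none in $\mc Q$. Then
\[
\Bigl|\int_{\mc T}\frac1\Sigma\sum_{d\in\mc M}\frac{A_d(bd)}d\,d\mu(b)\Bigr|\le7\delta\mu(\mc T)+(\log y)^{7-s/16}.
\]
\end{lemma}

\begin{proof}
Implied constants in this proof may depend on the parameters preceding $y$, except in Step 1, where they are absolute.

Put $\mc N=\mc M\mc T$. Let $g=g(n)$ be the part of $n$ composed of primes in the marked bins and in $\mc Q$. On $\mc N$ we have $g\le y$, and the possible values of $g$ have reciprocal sum at most $\Sigma$. Let $\rho(g)$ be the number of divisors $d\in\mc M$ of $g$, so that $\rho(g)\le\log^3y$ by \eqref{Ri}. Let $M_g$ be the mean of $A_d$ over these $d$.

For each such $d$, the quotient $n/d$ lies in $\mc T$, because $\mc T$ is a union of orbits. By \eqref{dilate},
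\begin{equation}\label{regroup}
\sum_{d\in\mc M}\frac1d\int_{\mc T}A_d(bd)\,d\mu(b)=\int_{\mc N}M_g(n)\rho(g)\,d\mu(n),
\end{equation}
and likewise $\int_{\mc N}\rho(g)\,d\mu=\Sigma\mu(\mc T)$.

\medskip
\emph{Step 1. The function $M_g$ is large only on a thin set.}
Let $\pi_l$ be the proportion of the divisors $d\in\mc M$ of $g$ that have $l(d)=l$. Under the measure $\rho\,d\mu$ on $\mc N$, the number $g$ is distributed as $dm_1\cdots m_{i_1}$. Here $d\in\mc M$ and the primes $m_i$ in the marked bins are independent, with probabilities proportional to their reciprocals.

The mean of $\sum_l\pi_l^2$ is the probability that $l(d)=l(d')$, where $d'$ is a uniformly chosen divisor of $g$ in $\mc M$. The probability that some $m_i$ divides $d$ is $O(1/\log y)$. Outside this event, $d'$ arises by omitting one of $R_i+1$ primes in the $i$-th marked bin, independently for each $i$. We may couple these choices so that the indices of the omitted primes are independent of $d$ and the $m_i$.

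Suppose $i$ is the first index for which the omitted prime is not $m_i$. Given the other variables, the event $l(d)=l(d')$ confines $\log m_i$ to an interval of length $2\log K$. This has probability $O(j_i^2\log K/\log y)$. By \eqref{Ri}, the mean of $\sum_l\pi_l^2$ is
\[
\ll\frac1{\log y}+\Bigl(\frac{j_0}{j_{i_1}}\Bigr)^5+\sum_{i\le i_1}\Bigl(\frac{j_0}{j_{i-1}}\Bigr)^5\frac{j_i^2\log K}{\log y}.
\]
It is therefore at most $C_1/\log y$, where $C_1$ depends only on $K$ and $j_0$. Call $g$ \emph{spread} if $\sum_l\pi_l^2\le C_1/(\delta\log y)$. The other $g$ contribute at most $\delta\Sigma\mu(\mc T)$ to \eqref{regroup}.

The function $A_d$ is constant on cells of level $l=l(d)$. Its mean over a cell of level $l+3$ is the mean of $\phi_{\mc R}(\xi/d)$ over $K^{l+3}$ consecutive points of $U\mathbb Z$. By telescoping, this is at most $T^2d/K^{l+3}\le\delta$ in absolute value.

Write $M_g=\sum_l\pi_lf_l$, where $f_l$ is a mean of functions $A_d$ with $l(d)=l$. Subtract from $f_l$ its means over the cells of level $l+3$. For decreasing $l$ in a fixed class modulo $3$, the resulting functions are martingale differences bounded by $2$.

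Choose $l_1$ with $K^2y\le K^{l_1}<K^3y$. For spread $g$, put
\[
Z_g=\{x:|M_g(x)|>4\delta\},
\]
and put $Z_g=\emptyset$ otherwise. By Azuma's inequality, $Z_g$ occupies a proportion at most
\[
6y^{-\eta},\qquad\text{where }\eta=\delta^3/(8C_1),
\]
of each cell of level $l_1$. Since $\eta$ does not depend on $u$, we may assume that $v=\lceil\delta u\rceil$ satisfies $\eta v\ge100$.

The absolute value of \eqref{regroup} is now at most $5\delta\Sigma\mu(\mc T)+\Omega$, where $\Omega$ is the integral of $\rho\,d\mu$ over the $n\in\mc N$ with $n\in Z_{g(n)}$.

\medskip
\emph{Step 2. Amplification by the primes of $\mc P$.}
For $N\in\mc P\mc N$, let $\tau(N)$ be the number of distinct $p\in\mc P$ with $p\mid N$ and $N/p\in Z_{g(N)}$. For every $p\in\mc P$ dividing $N$ we have $N/p\in\mc N$, again because $\mc T$ is a union of orbits. Hence $\Lambda\Omega=\int_{\mc P\mc N}\tau\rho\,d\mu$, and
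\[
(u+1)\int_{\mc P\mc N}\rho\,d\mu=\sum_{p\in\mc P}\int_{\mc N}\frac{v_p(n)+1}p\rho\,d\mu\le2\Lambda\Sigma\mu(\mc T).
\]
With $\mc E=\{N\in\mc P\mc N:\tau(N)\ge v\}$, it follows that
\[
\Omega\le2\delta\Sigma\mu(\mc T)+O(\mu(\mc E)\log^3y).
\]
By \eqref{closure}, $\mc E\subset\B$. It remains to prove that
\begin{equation}\label{goal}
\#(\mc E\cap[1,Y])\ll\Sigma(\log y)^{3-s/16}\,Y/L\qquad(X\le Y\le2XL).
\end{equation}
We may assume that $Y$ is a multiple of $y^6U$.

\medskip
\emph{Step 3. The thin sets have short descriptions.}
Divide $(0,Y]$ into \emph{blocks} of length $y^6U$, and each block into \emph{windows} of length $yU$. Call $p\in\mc P$ \emph{active} for $g$ and a window $W$ if $W$ meets $pZ_g$.

The set $pZ_g$ is a union of intervals of length $pU>yU$. For given $g$, the prime $p$ is thus active in a proportion $O(y^{-\eta})$ of the windows. Call $W$ \emph{light} for $g$ if the active primes have reciprocal sum at most $y^{-\eta/2}$. For each $g$, all but a proportion $O(y^{-\eta/2})$ of the windows are light.

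The \emph{pattern} of a block records all active triples $(g,W,p)$, with $W$ given by its position in the block. For a block $(x,x+y^6U]$, the pattern is determined by the following data, for each $p\in\mc P$:
\begin{itemize}
\item the residue of $x/U$ modulo $pK^{l_1}$;
\item a list of the members $n$ of $\mc M\mc R$ in the cells of level $0$ that meet $(x/p,(x+y^6U)/p+y^2U]$, giving the relative position of the cell of $n$ and the set of $d\in\mc M$ with $n\in d\mc R$.
\end{itemize}
Indeed, for $\xi\in U\mathbb Z$, the value $\phi_{\mc R}(\xi/d)$ depends only on the numbers of members of $d\mc R$ in the $2T^2d$ cells of level $0$ following $\xi$.

To describe the set of $d$, write $n=am$, where $a\le yy'$ is the $y$-smooth part. Let $t\le y'$ be the least positive integer such that $q\le tm_{<q}$ for all primes $q\mid m$. Then $n\in d\mc R$ exactly when $a/d$ is a member of $\B\cap[t,y']$ with at least $s$ prime factors in $\mc Q$. So $a$ and $t$ determine this set. Each list entry, together with its prime $p$, thus has at most $\exp(3\log^2y)$ possible values.

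Put $V=y^6\Sigma(\log y)^{-s/8}$, so that $V\ge y^4$. Call a block \emph{crowded} if its lists have more than $V$ entries in all. By Lemma \ref{overlap}, the mean number of entries is $O(y^6\Sigma(\log y)^{1-s/4})$. The crowded blocks therefore form a proportion $O((\log y)^{1-s/8})$. The other blocks have at most $\exp(4V\log^2y)$ different patterns.

\medskip
\emph{Step 4. The union bound.}
Let $r=\lceil V\log^3y\rceil$, so that $r\le y^7$. Call an uncrowded block \emph{rich} if it contains at least $r$ members $N$ of $\mc E$ whose windows are light for $g(N)$.

Fix a pattern. Let $\mc W$ be the set of pairs $(gp_1\cdots p_v,W)$ such that $W$ is light for $g$ and the $p_i$ are distinct active primes. Then
\begin{equation}\label{thin}
\sum_{(q,W)\in\mc W}\frac1q\le y^5\,\Sigma\,y^{-\eta v/2}\le y^{-44}.
\end{equation}
A rich block with this pattern contains distinct $N_1,\dots,N_r\in\B$ with $q_i\mid N_i$ and $N_i\in W_i$, for some pairs $(q_i,W_i)\in\mc W$.

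Fix these $r$ pairs. We may ignore the first block. If the block starts at $x$ and $n\in(x-U,x]$ is an integer, then $h_i=N_i-n$ lies in an interval of length $2yU$ determined by the position of $W_i$. Apply Lemma \ref{sieve} with $z=y^{2v+1}$ and $q=q_1\cdots q_r$. We sum over the classes $a$ modulo $q$ and over the distinct $h_i\equiv-a\pmod{q_i}$ in these intervals.

There are at most $3yU/q_i$ values of $h_i$. Each divisor sum in Lemma \ref{sieve} has mean at most $\zeta(3/2)+o(1)$ over these values, since $y$ is fixed and $U\to\infty$. Hence the number of blocks in question is at most
\[
\frac Y{U-1}\Bigl(\frac{Cr^4\log z}L\Bigr)^r3r^2\prod_{i\le r}\frac{3yU}{q_i}
\le\frac YU\prod_{i\le r}\frac{y^{30}}{q_i}.
\]
We sum over the pairs using \eqref{thin}, and then over the at most $e^r$ patterns. The rich blocks form a proportion at most $e^ry^{6-14r}\le1/y$.

For given $g$, the windows that are not light, or that lie in a crowded or rich block, form a proportion $O((\log y)^{1-s/8})$. By Lemma \ref{pairs}(ii), they contain $O((\log y)^{2-s/16}Y/(gL))$ members of $\B$ divisible by $g$. The sum over $g$ is acceptable in \eqref{goal}. Each block contains fewer than $r$ other members of $\mc E$, for a total of
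\[
\ll\frac{rY}{y^6U}\ll\Sigma(\log y)^{3-s/8}\frac YL.
\]
This proves \eqref{goal} and the lemma.
\end{proof}

\begin{lemma}\label{palmlemma}
The relation \eqref{palm} holds for all fixed $\lambda>0$ and $k\ge0$.
\end{lemma}

\begin{proof}
Split each set $\B^{(\nu)}$ of Lemma \ref{orbits} into classes according to the marked bins and the number $\omega$ of distinct prime factors in $\mc Q_0$. With $y=y_\nu$, there are at most $\log^5y$ classes, and $2^\omega\le(\log y)^{C_0}$.

For each class, choose $\mc Q\subset\mc Q_0$ uniformly at random, and let $\mc T$ consist of the members with no prime factor in $\mc Q$. Denote the integrand of Lemma \ref{core} by $\Phi(b,\mc Q)$, and put $\Phi(b,\emptyset)=0$. We multiply the inequality of that lemma by $2^\omega$, average over $\mc Q$ and sum over all classes. Since $s$ is large, we obtain
\begin{equation}\label{average}
\int_{\bigcup\B^{(\nu)}}\E_b\,\Phi(b,\mc Q)\,d\mu(b)\ll\delta,
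\end{equation}
where $\E_b$ is the mean over the sets $\mc Q$ containing no prime factor of $b$.

We have $\Phi(b,\mc Q)=\phi_\B(b)$ if both of the following hold:
\begin{enumerate}
\item[(a)] no member of $\B$ lies in $(b+tU,b+tU+2U/K]$ for any integer $0\le t\le2T^2$;
\item[(b)] every member $b'$ of $\B$ in $(b,b+3T^2U]$ belongs to $\mc R$.
\end{enumerate}
By Lemma \ref{pairs}(i), condition (a) fails on a set of measure $O(\lambda T/K)$.

For (b), fix $s'$ much larger than $s$. By Lemmas \ref{margin} and \ref{local}, all $b'\in\B$ outside a set of measure tending to $0$ as $y\to\infty$ lie in $\mc A_y$, have $y$-smooth part at most $y'$, and have at least $s'$ distinct prime factors in $\mc Q_0$. For the last property, split $\mc Q_0$ into $s'$ intervals of equal length on the $\log\log$ scale. By Lemma \ref{pairs}(ii), the measure of the $b$ with an exceptional neighbor $b'$ also tends to $0$. So does the measure of the $b$ that share a prime of $\mc Q_0$ with a neighbor, which is $O(\lambda T\sum_{q>w}q^{-2}\log^2q)$ by \eqref{closure} and Lemma \ref{pairs}(i).

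For the remaining $b$, each neighbor has $s'$ prime factors that lie in $\mc Q$ independently with probability $1/2$. The mean number of neighbors is $O(\lambda T)$. Taking $s'$ and then $y_1$ large, we find that (b) fails with total weight at most $\delta$, summed over all $\nu$. Thus \eqref{average} gives
\begin{equation}\label{phi}
\int_\B\phi_\B\,d\mu\ll\delta.
\end{equation}

Put $H=T^2U=\lambda TL$. The mean of $G_\B(b+tU)$ over $0\le t<T^2$ differs from the mean of $G_\B$ over $(b,b+H]$ by at most $2T^{-2}(B(b+2H)-B(b))$. By Lemma \ref{pairs}(i), the integral of this error is $O(\lambda/T)$. Changing the order of summation and integration in \eqref{phi}, we get
\[
\int_\B G_\B\,d\mu=\Bigl\langle G_\B(x)\,\frac LH\bigl(B(x)-B(x-H)\bigr)\Bigr\rangle+O(\delta).
\]
Since $T$ is large, Theorem \ref{thm1} shows that the right side is $c\langle G_\B\rangle+O(\delta)$. As $\delta$ is arbitrary, \eqref{palm} follows.
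\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} and Corollary \ref{cor}]
Write $P_k(\lambda)=\langle G_\B\rangle$. The interval $(x,x+\lambda L]$ contains more than $k$ members of $\B$ exactly when one of its members $b$ is followed by precisely $k$ others in the interval. This $b$ is then unique. Substituting $x+\lambda L=b+tL$, and using \eqref{palm} with dominated convergence, we obtain
\[
1-\sum_{j\le k}P_j(\lambda)=c\int_0^\lambda P_k(t)\,dt+o(1).
\]
The functions $e^{-c\lambda}(c\lambda)^k/k!$ satisfy these equations with no error term. Hence
\[
D_k(\lambda)=\limsup_{X\to\infty}\Bigl|P_k(\lambda)-e^{-c\lambda}\frac{(c\lambda)^k}{k!}\Bigr|
\]
satisfies $D_k(\lambda)\le\sum_{j<k}D_j(\lambda)+c\int_0^\lambda D_k(t)\,dt$. Gronwall's inequality and induction on $k$ give $D_k=0$.

On $[X,XL]$ we have $\log x\sim L$. The events that the count is at most $k$ are monotone in $\lambda$, and their limiting probabilities are continuous. We may therefore replace $\lambda L$ by $\lambda\log x$. Summing over the intervals $(X_i,X_{i+1}]$ with $X_{i+1}=X_i\log X_i$ proves Theorem \ref{thm2}.

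For $k=0$, equation \eqref{palm} now shows that the $b_n$ with $b_{n+1}-b_n>\lambda\log b_n$ have $\mu$-measure $ce^{-c\lambda}+o(1)$. By \eqref{asymp}, $L/b_n\sim c/n$ for $X<b_n\le XL$. The same summation proves Corollary \ref{cor}.
\end{proof}

\end{document}
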